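\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Sharp entropy gap for singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\geq 2$ the round sphere has the least entropy among all nonflat self-shrinkers in $\R^{n+1}$, and that all others have entropy larger by a definite amount. No compactness, smoothness or topological hypothesis is made. This confirms a conjecture of Colding-Ilmanen-Minicozzi-White, which for noncompact shrinkers was known only when $n=2$. The main step is to show that a nonflat shrinker of low entropy is the largest member of an $(n+2)$-sweepout of Gaussian space. As applications, we find the optimal constant in the local regularity theorem of Brakke and White, we characterize the cylinder $\R^k\times S^{n-k}$ as the singularity model of least entropy that splits off $\R^k$, and we show that every nonflat minimal hypercone has density greater than $\sqrt2$.
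\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Hypersurfaces $M_t\subset\R^{n+1}$ move by mean curvature flow if their normal velocity is the mean curvature vector. Every closed solution becomes singular in finite time. By Huisken's monotonicity formula \cite{Hui}, blowups at a singular point and blowdowns of ancient solutions have the form $\sqrt{-t}\,\Sigma$. Here the shrinker $\Sigma$ is a possibly singular critical point of the Gaussian area
\begin{equation}
F(\Sigma)=\int_\Sigma\rho,\qquad \rho(x)=(4\pi)^{-n/2}e^{-|x|^2/4}.
\end{equation}
The number $F(\Sigma)$ is the Gaussian density of the singularity. It is also the entropy of $\Sigma$, which Colding-Minicozzi \cite{CM} define as the supremum of $F$ over all translates and dilates.

The basic shrinkers are the cylinders $\R^k\times S^{n-k}(\sqrt{2(n-k)})$, and the flows modeled on them are now well understood. Du-Zhu \cite{DZ} found the quantized asymptotics of ancient flows with a cylindrical blowdown in all dimensions. Bamler-Lai \cite{BL} classified these flows and proved the mean convex neighborhood conjecture; see \cite{BSW} for topological consequences. All of this work starts from the hypothesis that the shrinker is a cylinder. The complementary problem is to recognize the cylinders among all singularities, and in particular to decide whether they are the simplest ones as measured by entropy.

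A hyperplane has entropy $1$. The entropy of $\R^k\times S^m(\sqrt{2m})$ is $\Lambda_m=|S^m|(m/2\pi e)^{m/2}$, and Stone \cite{Sto} showed that
\begin{equation}\label{stone}
2>\Lambda_1>\tfrac32>\Lambda_2>\Lambda_3>\cdots,\qquad \lim_{m\to\infty}\Lambda_m=\sqrt2 .
\end{equation}
Colding-Ilmanen-Minicozzi-White \cite{CIMW} proved that the round sphere has the least entropy among \emph{closed} smooth shrinkers, with a gap. They conjectured, for $n\le 6$, that the same holds among all nonflat shrinkers \cite[Conj 0.10]{CIMW}. Their companion conjecture on closed hypersurfaces was settled by Bernstein-Wang \cite{BW1} and J.~J.~Zhu \cite{Zhu}; Ketover-Zhou \cite{KZ} gave a min-max approach for surfaces. The conjecture on all shrinkers was proved for $n=2$ by Bernstein-Wang \cite{BW2}, using Brendle's classification of shrinkers of genus zero \cite{Bre2}. For $n\geq3$, the bound $\Lambda_n$ has been available only when compactness or nontrivial topology forces a perturbation of the shrinker to become singular, as in \cite{IW,BW3,BW4}. These methods do not apply to a shrinker that is topologically a hyperplane.

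In the present paper, we prove the conjecture in all dimensions. There are three ingredients:
\begin{itemize}
\item a sweepout theorem, which uses no topological information about the shrinker,
\item an index estimate for shrinkers of low entropy,
\item min-max theory on closed approximations of Gaussian space.
\end{itemize}

\subsection{Main results}
Throughout the paper $n\geq2$. We work with the class of shrinkers that arise from tangent flows of integral Brakke flows.

\begin{definition}[shrinker]
A \emph{shrinker} in $\R^{n+1}$ is a nonzero integral $n$-varifold $V$ such that $F(V):=\int\rho\,d\|V\|<\infty$ and
\begin{equation}\label{stationary}
\int\Big(\Div_TX-\tfrac12\langle x,X\rangle\Big)\rho\,dV(x,T)=0\qquad\text{for all }X\in C^1_c(\R^{n+1},\R^{n+1}).
\end{equation}
It is \emph{flat} if it is a hyperplane through the origin with multiplicity one. We write $\mathbb S$ for the sphere $S^n(\sqrt{2n})$ with multiplicity one.
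\end{definition}

\begin{theorem}[entropy gap theorem]\label{main}
For every $n\geq2$ there is a $\delta_n>0$ such that every shrinker $V$ in $\R^{n+1}$ with
\[
F(V)<\Lambda_n+\delta_n
\]
is either flat or equal to $\mathbb S$.
\end{theorem}

The constant $\delta_n$ comes from a compactness argument. We do not determine its optimal value, which is $\Lambda_1-\Lambda_2$ for smooth shrinkers in $\R^3$ by \cite{BW2}.

The main new ingredient is the following theorem. For a set $G$ of locally finite perimeter and an open set $O$, let $P(G;O)=\int_O\rho\,d|D1_G|$ and $P(G)=P(G;\R^{n+1})$. We identify sets that differ by a null set.

\begin{theorem}[sweepout theorem]\label{sweepout}
Let $V$ be a nonflat shrinker with $F(V)<2$ and with discrete singular set. Then there is an $L^1_{\mathrm{loc}}$-continuous family of sets $G_z\subset\R^{n+1}$, parametrized by the closed unit ball $D\subset\R^{n+2}$, such that:
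\begin{enumerate}[(i)]
\item $G_{-z}$ is the complement of $G_z$ for $z\in\partial D$.
\item $|D1_{G_0}|=\|V\|$, and $P(G_z)\leq F(V)$ for all $z$. For every neighborhood $O$ of $0$ we have $\sup_{z\notin O}P(G_z)<F(V)$.
\item $P(G_z;B_r(x))\leq C(n)r^n$ for all $z$, $x$ and $r\leq1/2$.
\end{enumerate}
\end{theorem}

The strategy of comparing a minimal hypersurface with a min-max width by means of a canonical family is due to Marques-Neves \cite{MN1}, and was brought to shrinkers in \cite{KZ}. Their families consist of conformal images, or translates and dilates, together with parallel hypersurfaces. These families are homotopically nontrivial only because the genus is positive. Our family is different, and it is nontrivial whenever the shrinker is not flat.

We now give some applications. Recall that a Brakke flow is unit-regular if it is smooth near every point of Gaussian density one. We write $\Theta(X,r)$ for the Gaussian density ratio at $X$ and scale $r$, and $\mathcal P(X,r)$ for the backward parabolic ball. The local regularity theorem of Brakke and White \cite{Bra,Whi2} requires density ratios below $1+\eps(n)$, for an unspecified $\eps(n)>0$. We obtain the optimal threshold.

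\begin{corollary}[sharp regularity theorem]\label{cor-reg}
\leavevmode
\begin{enumerate}[(a)]
\item In a unit-regular integral Brakke flow of finite entropy in $\R^{n+1}$, every point of density less than $\Lambda_n$ is regular. Every singular point of density less than $\Lambda_n+\delta_n$ is a spherical singularity.
\item For every $\Lambda<\Lambda_n$ there is a $C=C(n,\Lambda)$ with the following property. If a smooth properly embedded flow satisfies $\Theta(X,r)\leq\Lambda$ for all $X\in\mathcal P(X_0,r)$, then $|A|\leq C/r$ in $\mathcal P(X_0,r/2)$.
\end{enumerate}
\end{corollary}

The shrinking sphere shows that $\Lambda_n$ cannot be increased. By \eqref{stone}, $\Lambda=\sqrt2$ is allowed in every dimension. The next corollary gives an entropy criterion for the hypothesis of \cite{DZ,BL}.

\begin{corollary}[characterization of cylinders]\label{cor-cyl}
Let $0\leq k\leq n-2$, and let $\mathcal M$ be a unit-regular integral Brakke flow in $\R^{n+1}$ with entropy less than $\Lambda_{n-k}+\delta_{n-k}$.
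\begin{enumerate}[(a)]
\item Every tangent flow of $\mathcal M$, at a point or at $-\infty$, that splits off $\R^k$ is a hyperplane or a round shrinking $\R^k\times S^{n-k}$, with multiplicity one.
\item If the entropy is less than $\Lambda_{n-k}$, then at each time the singular set has Hausdorff dimension at most $k-1$. For $k=0$ it is empty.
\end{enumerate}
\end{corollary}

\begin{corollary}[density of minimal cones]\label{cor-cone}
Every nonflat stationary integral $n$-dimensional cone in $\R^{n+1}$ has density greater than $\Lambda_n$, and hence greater than $\sqrt2$. In particular, a stationary integral $n$-varifold in $\R^{n+1}$ is smooth near every point of density at most $\sqrt 2$.
\end{corollary}

The densities of the Simons cones tend to $\sqrt2$, so this is the best constant that is independent of $n$. Ilmanen-White \cite{IW} proved the bound $\sqrt2$ for area-minimizing cones with an isolated singularity and nontrivial topology, and Bernstein-Wang \cite{BW4} treated topologically nontrivial minimal cones in low dimensions. The best constant for cones in a fixed dimension is the subject of the Solomon-Yau conjecture. For cones with a smooth link, Corollary \ref{cor-cone} is weaker than that conjecture, and we do not rely on any work on it.

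\subsection{Organization of the paper}
In Section \ref{sec-low}, we study shrinkers with $F\leq\Lambda_n$. By induction on the dimension their singularities are isolated. We show that, apart from hyperplanes and $\mathbb S$, they have Morse index at least $n+3$. This extends an argument of Colding-Minicozzi \cite{CM}; see also \cite{Zhu} for singular shrinkers.

In Section \ref{sec-sweep}, we prove Theorem \ref{sweepout}. A hyperplane through the origin cuts a nonflat shrinker into two pieces, and both are unstable, with the height function as a test function. This observation goes back to the two-piece theorem of Ros \cite{Ros}, and was used for shrinkers by Brendle \cite{Bre2}. We move each piece with normal speed proportional to the height. The moving pieces are parallel hypersurfaces for the hyperbolic metric of the half-space, and their Gaussian area decreases by a computation of Heintze-Karcher type. Such computations are known for static potentials from the work of Galloway \cite{Gal} and Brendle \cite{Bre1}. Moving the two pieces in opposite directions deforms the shrinker into the cutting hyperplane. Doing this for all hyperplanes at once, and interpolating with one-sided motions, gives the sweepout.

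In Section \ref{sec-gap}, we prove Theorem \ref{main}. If there were a counterexample, min-max theory applied to its sweepout would produce a nonflat shrinker with $F\leq\Lambda_n$ and index at most $n+2$. This can only be $\mathbb S$, which we exclude by a small change of the weight.

In Section \ref{sec-app}, we prove the corollaries.

\section{Shrinkers of low entropy}\label{sec-low}

\subsection{Basic setup}
Equation \eqref{stationary} says that $V$ is stationary for the metric $g=\rho^{2/n}g_{\mathrm{Euc}}$, whose $n$-dimensional area is $F$. A stationary integral cone is a shrinker, and its Gaussian area is its density at the vertex. If $V=\R\times V'$, then $V'$ is a shrinker with $F(V')=F(V)$.

\begin{lemma}[basic estimates]\label{basic}
Let $V$ be a shrinker.
\begin{enumerate}[(i)]
\item $\int|x|^2\rho\,d\|V\|\leq2nF(V)$ and $\int x\rho\,d\|V\|=0$.
\item The density satisfies $1\leq\Theta(V,x)\leq F(V)$ on $\spt V$. Moreover, $\|V\|(B_r(x))\leq C(n)F(V)r^n$ for all $x$ and $r\leq1$.
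\item If $\spt V$ lies on one side of a hyperplane through the origin, then $V$ is an integer multiple of that hyperplane.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), first take $X=\eta(|x|)x$ in \eqref{stationary}, where $\eta$ is a nonincreasing cutoff function, and then take cutoffs of constant vector fields. Part (iii) follows from (i) and the constancy theorem.

For $x_0\in\R^{n+1}$ and $0<t_0<1$ we have
\[
(4\pi t_0)^{-n/2}\int e^{-|x-x_0|^2/4t_0}\,d\|V\|\leq F(V).
\]
This is the computation of \cite[Sec 7.2]{CM} along the path $(sx_0,1-(1-t_0)s^2)$, $0\le s\le 1$. It uses only \eqref{stationary}, and all integrals in it converge because $t_0<1$ and $F(V)<\infty$. The upper bounds in (ii) follow. The lower bound holds for every integral varifold with locally bounded mean curvature.
\end{proof}

Let $\Sigma$ be the set of points near which $\spt V$ is a smooth embedded hypersurface. The singular set is $\spt V\setminus\Sigma$. For a unit normal $\nu$ we put $H=\Div_\Sigma\nu$, so that $H=\frac12\langle x,\nu\rangle$ on $\Sigma$.

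\begin{lemma}[structure]\label{structure}
Let $V$ be a nonflat shrinker with $F(V)<2$ and with discrete singular set. Then $\Sigma$ is connected and has multiplicity one, and $A\neq0$ on a dense subset of $\Sigma$. Every open half-space whose boundary contains the origin meets $\Sigma$. The complement of $\spt V$ is the disjoint union of two open sets $E$ and $E'$, which lie on opposite sides of $\Sigma$.
\end{lemma}
\begin{proof}
The multiplicity is one by Lemma \ref{basic}(ii). By the area bound there, isolated points can be cut off in \eqref{stationary}. Thus each component of $\Sigma$ is itself a shrinker and has $F\geq1$, so there is only one component. The hypersurface $\Sigma$ is real analytic. If $A$ vanished on an open set, then $\Sigma$ would lie in a hyperplane through the origin and $V$ would be flat. The statement on half-spaces follows from Lemma \ref{basic}(iii). Finally, the complement of a discrete subset of $\R^{n+1}$ is simply connected, so the properly embedded hypersurface $\Sigma$ separates it.
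\end{proof}

\subsection{Regularity}
Theorem \ref{main} is proved by induction on $n$. For the rest of this section we assume:
\begin{equation}\label{IH}
\text{if $n\geq3$, then every nonflat shrinker in $\R^n$ has $F\geq\Lambda_{n-1}$.}
\end{equation}

\begin{proposition}[isolated singularities]\label{regularity}
Let $V$ be a shrinker with $F(V)\leq\Lambda_n$. Then its singular set is discrete, and is empty if $n=2$. Every tangent cone at a singular point is the multiplicity one cone over a closed connected smooth minimal hypersurface $\Gamma\subset S^n$ that is not totally geodesic. The convergence to the tangent cone is smooth away from the vertex.
\end{proposition}
\begin{proof}
Let $\mathbf C$ be a tangent cone of $V$. By Lemma \ref{basic}(ii), $F(\mathbf C)\leq\Lambda_n<3/2$. A tangent cone of $\mathbf C$ at a point other than the vertex has the form $\R\times\mathbf C'$, with $F(\mathbf C')\leq\Lambda_n$. If $n\geq3$, then $\mathbf C'$ is flat by \eqref{IH} and \eqref{stone}. If $n=2$, then $\mathbf C'$ consists of fewer than three rays counted with multiplicity, so it is again flat.

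By Allard's theorem \cite{All}, $\mathbf C$ is smooth with multiplicity one away from the vertex, and every blowup sequence converges smoothly there. Hence the singular points of $V$ are isolated. At a singular point $\mathbf C$ is not flat, so its link is connected by Lemma \ref{structure}. For $n=2$ this is impossible, since the link would be a great circle.
\end{proof}

For $\Gamma$ as above, Simons \cite{Sim} proved that the largest eigenvalue $\kappa$ of $\Delta_\Gamma+|A_\Gamma|^2$ is at least $n-1$. Thus there is a function $\varphi>0$ on $\Gamma$ with
\begin{equation}\label{simons}
\Delta_\Gamma\varphi+|A_\Gamma|^2\varphi=\kappa\varphi,\qquad\kappa\geq n-1.
\end{equation}

\subsection{Index estimate}
The second variation of $F$ is
\[
I(u)=I_0(u)-\frac12\int_\Sigma u^2\rho,\qquad\text{where}\quad I_0(u)=\int_\Sigma\big(|\nabla u|^2-|A|^2u^2\big)\rho .
\]
The \emph{index} of $V$ is the supremum of the dimensions of the spaces of compactly supported Lipschitz functions on $\Sigma$ on which $I$ is negative definite. By approximation, smooth functions give the same number. Let $\mathcal L=\Delta_\Sigma-\frac12\langle x,\nabla\rangle$ and $\nu_e=\langle\nu,e\rangle$ for $e\in\R^{n+1}$. By \cite[Thm 5.2]{CM},
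\begin{equation}\label{jacobi}
\mathcal LH+|A|^2H=\tfrac12H,\qquad\mathcal L\nu_e+|A|^2\nu_e=0 .
\end{equation}

\begin{proposition}[index estimate]\label{index}
Let $V$ be a nonflat shrinker with $F(V)\leq\Lambda_n$. If $V\neq\mathbb S$, then its index is at least $n+3$.
\end{proposition}
\begin{proof}
Proposition \ref{regularity} and Lemma \ref{structure} apply to $V$.

\textbf{Step 1:} We have $\nu_e\not\equiv0$ for $e\neq0$. Otherwise $V$ splits as $\R\times V'$ with $V'$ nonflat. For $n\geq3$ this contradicts \eqref{IH}. For $n=2$, $V'$ is a smooth properly embedded shrinking curve other than a line. It is therefore the circle \cite[Sec 10]{CM}, and $\Lambda_1>\Lambda_2$ gives a contradiction.

\textbf{Step 2:} It suffices to find a two-dimensional space $W$ of compactly supported Lipschitz functions such that the form
\begin{equation}\label{form}
(\xi,e)\mapsto I_0(\xi)-\frac12\int_\Sigma(\xi+\nu_e)^2\rho
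\end{equation}
is negative definite on $W\times\R^{n+1}$.

Indeed, singular points are isolated and occur only for $n\geq3$. By Lemma \ref{basic} there are cutoff functions $\eta_i\in C^\infty_c(\Sigma,[0,1])$, eventually equal to $1$ on any compact subset of $\Sigma$, with $\int|\nabla\eta_i|^2(1+|x|^2)\rho\to0$. For $\xi\in W$ and large $i$, integration by parts and \eqref{jacobi} give
\[
I_0(\xi+\eta_i\nu_e)=I_0(\xi)+\int|\nabla\eta_i|^2\nu_e^2\rho .
\]
So the forms $(\xi,e)\mapsto I(\xi+\eta_i\nu_e)$ converge to \eqref{form}, and are negative definite for large $i$.

\textbf{Step 3:} We distinguish three cases according to the sign of $H$.

\textbf{Case 1:} $H$ changes sign. Let $H_\pm$ be its positive and negative parts. By \eqref{jacobi} and $|H|\leq|x|/2$, for large $i$ we have
\[
I_0(\eta_iH_\pm)=\int\big(|\nabla\eta_i|^2-\tfrac12\eta_i^2\big)H_\pm^2\,\rho<0 .
\]
Fix such an $i$. The two functions $\eta_iH_\pm$ are $I_0$-orthogonal, so $I_0$ is negative definite on their span $W$. By Step 1, the form \eqref{form} is negative definite.

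\textbf{Case 2:} $H\equiv0$. Then $V$ is the cone over a hypersurface $\Gamma$ as in Proposition \ref{regularity}, and $n\geq3$. On $\Gamma$ we have $\Delta_\Gamma\nu_e+|A_\Gamma|^2\nu_e=0$, so $\nu_e$ is orthogonal to the function $\varphi$ from \eqref{simons}. Hence for $\xi=f(r)\varphi$, $r=|x|$, the form \eqref{form} equals $I(\xi)-\frac12\int\nu_e^2\rho$. Here $I(\xi)$ is a positive constant times
\[
\mathcal Q(f)=\int_0^\infty\Big(f'^2-\frac{\kappa}{r^2}f^2-\frac12f^2\Big)r^{n-1}e^{-r^2/4}\,dr .
\]
We need a two-dimensional space of compactly supported $f$ on which $\mathcal Q$ is negative definite.

If $n\leq4$, then $\kappa>(n-2)^2/4$. By the sharpness of Hardy's inequality there is an $f_0\in C_c^\infty(0,\infty)$ with $\int(f_0'^2-\kappa r^{-2}f_0^2)r^{n-1}dr<0$. Then $\mathcal Q(f_0(\cdot/\eps))<0$ for all small $\eps$, and we take two such functions with disjoint supports.

If $n\geq5$, take $f=q/r$ with $q\in\mathrm{span}\{1,r^2\}$. Integration by parts gives
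\[
\mathcal Q(q/r)=\int_0^\infty\Big(q'^2-q^2-\frac{\kappa-n+3}{r^2}\,q^2\Big)r^{n-3}e^{-r^2/4}\,dr .
\]
For the measure $r^{n-3}e^{-r^2/4}dr$, the functions $1$ and $r^2-2(n-2)$ are eigenfunctions of the Dirichlet form, with eigenvalues $0$ and $1$. So $\int q'^2\leq\int q^2$ for this measure, and $\mathcal Q(q/r)<0$ for $q\neq0$. Cutting off at $r=\eps$ and at $r=1/\eps$ changes $\mathcal Q$ by $O(\eps^{n-4})$. This gives the required space.

\textbf{Case 3:} $H$ does not change sign and $H\not\equiv0$. By the strong maximum principle we may assume $H>0$. We show that this forces $V=\mathbb S$.

Suppose that $x_0$ is a singular point, and let $m(r)$ be the maximum of $H$ on $\Sigma\cap\partial B_r(x_0)$. Since $H$ is bounded near $x_0$, there are $r_i\to0$ such that $r^{1/4}m(r)\leq r_i^{1/4}m(r_i)$ for all $r\leq r_i$. Consider the functions $y\mapsto H(x_0+r_iy)/m(r_i)$. By \eqref{jacobi}, Proposition \ref{regularity} and the Harnack inequality, a subsequence converges to a positive solution of $\Delta u+|A|^2u=0$ on the regular part of a tangent cone. The limit satisfies $u\leq|y|^{-1/4}$ for $|y|\leq1$. With $\Gamma$ the link of this cone, the function $f(r)=\int_\Gamma u(r\,\cdot)\varphi>0$ solves
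\[
r^2f''+(n-1)rf'+\kappa f=0 .
\]
Both roots of $\gamma^2+(n-2)\gamma+\kappa=0$ have real part at most $-1/2$, because $n\geq3$ and $\kappa\geq n-1$. So no nonzero solution is $O(r^{-1/4})$ as $r\to0$, a contradiction.

Thus $\Sigma$ is a smooth properly embedded shrinker with $H>0$. It has Euclidean volume growth \cite{CZ}, so it is a round cylinder $\R^{n-m}\times S^m$ with $1\leq m\leq n$ by \cite[Thm 0.17]{CM}. By \eqref{stone}, $m=n$.
\end{proof}

\section{Proof of the sweepout theorem}\label{sec-sweep}
In this section $V$ satisfies the hypotheses of Theorem \ref{sweepout}. We take $\Sigma$, $E$ and $E'$ from Lemma \ref{structure}, and let $\nu$ point into $E'$.

\subsection{Construction of the family}
For $p=(v,c)\in\R^{n+1}\times\R$, write $\ell(x)=\langle v,x\rangle$. We define speed functions on $\R^{n+1}$ by $w_0=0$ and
\begin{equation}
w_p=\begin{cases}\ell+\dfrac{c}{|v|}\,|\ell|&\text{if }|c|\leq|v|,\ v\neq0,\\[2mm]
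\ell+\operatorname{sgn}(c)\sqrt{\ell^2+c^2-|v|^2}&\text{if }|c|>|v|.\end{cases}
\end{equation}
The function $w_p(x)$ is continuous in $(p,x)$ and Lipschitz in $x$ with constant $2|v|$. It satisfies $w_{sp}=sw_p$ for $s>0$. On compact subsets of $\{w_p\neq0\}$ we have $w_{p'}\to w_p$ smoothly as $p'\to p$.

Each of the sets $U^\pm_p=\{\pm w_p>0\}$ is empty, or an open half-space whose boundary contains the origin, or all of $\R^{n+1}$. On $U_p^\pm$ the function $w=|w_p|$ is smooth and satisfies
\begin{equation}\label{admissible}
D^2w\geq0,\qquad w-\langle x,Dw\rangle\geq0 .
\end{equation}
Indeed, $w$ is either linear or of the form $\pm\ell+\sqrt{\ell^2+b^2}$ with $b>0$. In the second case $w-\langle x,Dw\rangle=b^2/\sqrt{\ell^2+b^2}$.

We give $U^\pm_p$ the metric $w^{-2}g_{\mathrm{Euc}}$. Consider a path that starts at $x$ and has length at most $L$ in this metric. The Lipschitz bound shows that along the path
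\begin{equation}\label{gronwall}
e^{-2|v|L}w(x)\leq w\leq e^{2|v|L}w(x).
\end{equation}
In particular, its Euclidean length is at most $Le^{2|v|L}w(x)$, and the metric is complete.

For $x\in U_p^\pm$, let $d_p(x)$ be the distance in this metric from $x$ to $\spt V\cap U^\pm_p$. This set is nonempty by Lemma \ref{structure}. \emph{This is the point at which a hyperplane would fail.} We put $d_p=\infty$ on $\{w_p=0\}$ and define
\begin{equation}
Z_p^\pm=\{x\in U^\pm_p:d_p(x)\leq1\},\qquad E_p=(E\cup Z_p^+)\setminus Z^-_p .
\end{equation}
In words, $E_p$ is obtained by moving the boundary of $E$ for unit time with outward normal speed $w_p$.

\begin{lemma}[continuity]\label{continuity}
The map $p\mapsto E_p$ is continuous in $L^1_{\mathrm{loc}}$, and $E_0=E$. If $v$ stays bounded, then $E_p\to\R^{n+1}$ as $c\to\infty$, and $E_p\to\emptyset$ as $c\to-\infty$.
\end{lemma}
\begin{proof}
Fix $x\notin\spt V$ and let $p'\to p$. If $w_p(x)=0$, then $d_{p'}(x)\to\infty$ by the bound on Euclidean length. Suppose $w_p(x)\neq0$. By \eqref{gronwall}, the paths from $x$ of bounded length for $p'$ stay in a fixed compact subset of $\{w_p\neq0\}$, where $w_{p'}/w_p\to1$ uniformly. Hence $d_{p'}(x)\to d_p(x)$.

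The set $\{d_p=1\}$ is null, because $|Dd_p|=1/w\neq0$ almost everywhere on $U_p^\pm\setminus\spt V$. So $1_{E_{p'}}\to1_{E_p}$ almost everywhere. The last statement holds because $w_p\to\pm\infty$ locally uniformly.
\end{proof}

\subsection{Area estimate}
\begin{proposition}[area estimate]\label{area}
The sets $E_p$ have the following properties.
\begin{enumerate}[(a)]
\item $P(E_p)\leq F(V)$.
\item For every $\eps>0$ there is a $\sigma(\eps)>0$ such that $P(E_p)\leq F(V)-\sigma(\eps)$ for $|p|\geq\eps$.
\item $P(E_p;B_r(x))\leq C(n)r^n$ for $r\leq1/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1:} Parametrizing the boundary. Let
\[
\Sigma_p^+=E'\cap U^+_p\cap\{d_p=1\},\qquad\Sigma^-_p=E\cap U^-_p\cap\{d_p=1\}.
\]
By the bound on Euclidean length, every point of $\{w_p=0\}\setminus\spt V$ has a neighborhood that misses $Z_p^\pm$. Therefore the topological boundary of $E_p$ satisfies
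\begin{equation}\label{boundary}
\partial E_p\subset\Sigma^+_p\cup\Sigma_p^-\cup\big(\spt V\cap\{w_p=0\}\big).
\end{equation}
The perimeter measure is bounded by Hausdorff measure on the topological boundary, so it suffices to estimate the right hand side. We discuss $\Sigma_p^+$. The discussion of $\Sigma_p^-$ is the same, with $-\nu$ in place of $\nu$.

A point of $\Sigma^+_p$ is joined to some $y\in\spt V\cap U^+_p$ by a minimizing geodesic of length one, which lies in $E'$ apart from $y$. A small geodesic ball centered on this geodesic touches $\spt V$ at $y$ from one side. So every tangent cone at $y$ lies in a half-space. It is flat by Lemma \ref{basic}(iii) and $F(V)<2$. Thus $y\in\Sigma$ by Allard's theorem, and the geodesic leaves $y$ in the direction $\nu$.

For $y\in\Sigma\cap U_p^+$, let $\Phi_t(y)$ be the unit speed geodesic with initial velocity $w(y)\nu(y)$. Put
\[
Y^+_p=\{y\in\Sigma\cap U^+_p:d_p(\Phi_1(y))=1\}.
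\]
We have shown that $\Sigma_p^+\subset\Phi_1(Y_p^+)$. Since these geodesics minimize the distance to $\spt V$, the map $(y,t)\mapsto\Phi_t(y)$ is injective on $Y^+_p\times(0,1)$, and there are no focal points for $t<1$.

\textbf{Step 2:} Monotonicity of the Jacobian. Up to the first focal point, $\Phi_t$ maps a neighborhood of $y$ to a smooth hypersurface that moves with Euclidean velocity $w\nu$. Here $\nu$ now denotes the normal of the moving hypersurface, $T$ its tangent space, and $\nabla$ its gradient. The standard variation formulas are
\begin{gather*}
\partial_tH=-\Delta w-|A|^2w=-\tr_TD^2w+H\partial_\nu w-|A|^2w,\\
\partial_t\langle x,\nu\rangle=w-\langle x,\nabla w\rangle=w-\langle x,Dw\rangle+\langle x,\nu\rangle\partial_\nu w,\qquad\partial_tw=w\,\partial_\nu w .
\end{gather*}
For $\phi=H-\frac12\langle x,\nu\rangle$, they combine with \eqref{admissible} to give
\begin{equation}\label{riccati}
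\partial_t\Big(\frac\phi w\Big)=-|A|^2-\frac1w\Big(\tr_TD^2w+\frac12\big(w-\langle x,Dw\rangle\big)\Big)\leq-|A|^2 .
\end{equation}
Since $\phi=0$ at $t=0$, we get $\phi\leq0$. Let $J_p(y,t)$ be the Euclidean Jacobian of $\Phi_t$ at $y$, multiplied by $\rho(\Phi_t(y))/\rho(y)$. Then
\begin{equation}\label{J}
J_p(y,0)=1,\qquad\partial_t\log J_p=w\phi\leq0 .
\end{equation}
So for $y\in Y_p^+$ the function $J_p(y,\cdot)$ is nonincreasing on $[0,1]$. The area formula yields
\begin{equation}\label{areaformula}
\int_{\Sigma_p^+}\rho\,d\mathcal H^n\leq\int_{Y_p^+}J_p(y,1)\rho(y)\,d\mathcal H^n(y)\leq\int_{\Sigma\cap U^+_p}\rho\,d\mathcal H^n.
\end{equation}
Adding the three contributions in \eqref{boundary} proves (a).

\textbf{Step 3:} Proof of (b). Let $p\neq0$. By Lemma \ref{structure} there is a $y_0\in\Sigma$ with $w_p(y_0)\neq0$ and $A(y_0)\neq0$; say $w_p(y_0)>0$. By \eqref{riccati} and \eqref{J}, there are $t_0,\theta\in(0,1)$ and a neighborhood $Y_0\subset\Sigma$ of $y_0$ such that $J_{p'}(y,t_0)\leq1-\theta$ for all $y\in Y_0$ and all $p'$ near $p$. For $s\geq1$ and $y\in Y_0\cap Y^+_{sp'}$, homogeneity gives
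\[
J_{sp'}(y,1)\leq J_{sp'}(y,t_0/s)=J_{p'}(y,t_0)\leq1-\theta .
\]
By \eqref{areaformula}, $P(E_{sp'})\leq F(V)-\theta F(Y_0)$. Now (b) follows from the compactness of $\{|p|=\eps\}$.

\textbf{Step 4:} Proof of (c). Write $B_r=B_r(x)$. The last set in \eqref{boundary}, and the geodesics that start in $B_{2r}$, contribute at most $Cr^n$ by Lemma \ref{basic}(ii). Let $Y'$ be the set of $y\in Y_p^+\setminus B_{2r}$ with $\Phi_1(y)\in B_r$. Each of these geodesics has Euclidean length $\int w\,dt\geq r$ inside $B_{2r}$. In the coordinates $(y,t)$, the measure $\rho\,dx$ is $J_p\,w\,\rho(y)\,d\mathcal H^n(y)\,dt$. By injectivity and \eqref{J},
\[
r\int_{Y'}J_p(y,1)\rho(y)\,d\mathcal H^n(y)\leq\int_{B_{2r}}\rho\,dx\leq Cr^{n+1}.
\]
This proves (c).
\end{proof}

\subsection{Closing up the family}
For a unit vector $e$ and $t\in[-\infty,\infty]$, let $\Pi^e_t=\{\langle x,e\rangle>-t\}$. In particular $\Pi^e_{-\infty}=\emptyset$ and $\Pi^e_\infty=\R^{n+1}$.

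\begin{lemma}[cutting by half-spaces]\label{cutting}
If $P(G)<\infty$, then for all $t$,
\[
P(G\cup\Pi^e_t)\leq P(G)+\frac12\int_{\Pi_0^e\setminus G}|x|\rho,\qquad P(G\cap\Pi^e_t)\leq P(G)+\frac12\int_{(G\setminus\Pi^e_t)\setminus\Pi_0^e}|x|\rho .
\]
\end{lemma}
\begin{proof}
We have $\Div(\rho e)=-\frac12\langle x,e\rangle\rho$. So every set $K$ satisfies $\frac12\int_K\langle x,e\rangle\rho\leq P(K)$, with equality for $K=\Pi^e_t$. Together with the submodularity of the perimeter, this gives
\[
P(G\cup\Pi^e_t)-P(G)\leq P(\Pi^e_t)-P(G\cap\Pi^e_t)\leq\frac12\int_{\Pi^e_t\setminus G}\langle x,e\rangle\rho .
\]
The first inequality follows. Applying this estimate to the complements gives $P(G\cap\Pi^e_t)-P(G)\leq-\frac12\int_{G\setminus\Pi^e_t}\langle x,e\rangle\rho$, which implies the second.
\end{proof}

\begin{lemma}[large parameters]\label{large}
There is an $R\geq1$ such that for all unit vectors $e$,
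\begin{align*}
\int_{\Pi^e_0\setminus E_{(Re,c)}}|x|\rho&\leq\tfrac12\sigma(1)\qquad\text{if }c\geq-R/2,\\
\int_{E_{(Re,c)}\setminus\Pi^e_0}|x|\rho&\leq\tfrac12\sigma(1)\qquad\text{if }c\leq R/2 .
\end{align*}
\end{lemma}
\begin{proof}
By Lemma \ref{structure} and compactness of the unit sphere, there is an $L_0$ such that for every $e$ some $y\in\Sigma$ satisfies $|y|\leq L_0$ and $\langle y,e\rangle\geq1/L_0$. Let $L\geq L_0$ and $p=(Re,c)$ with $c\geq-R/2$. Then $w_p\geq\frac R2\langle x,e\rangle$ on $\Pi^e_0$. If $|x|\leq L$ and $\langle x,e\rangle\geq1/L$, the straight segment from $x$ to $y$ shows that $d_p(x)\leq4L^2/R$. Hence $E_p$ contains all such $x$ once $R\geq4L^2$. Taking $L$ large proves the first estimate. The second is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sweepout}]
We identify $D$ with $\{|v|\leq R+1\}\times[-\infty,\infty]$ by an odd homeomorphism. Set $E_{(v,\infty)}=\R^{n+1}$ and $E_{(v,-\infty)}=\emptyset$. For $|v|\leq R$, let $G_{(v,c)}=E_{(v,c)}$.

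Choose a continuous odd map $\tau:[-\infty,\infty]\to[-\infty,\infty]$ with $\tau(c)=\infty$ for $c\geq R/2$, and an increasing homeomorphism $\theta:[R,R+1]\to[-\infty,\infty]$. For $R\leq|v|\leq R+1$, put $e=v/|v|$ and
\begin{gather*}
G_{(v,c)}=\big(E_{(Re,c)}\cup\Pi^e_a\big)\cap\Pi^e_b,\\
a=\min\{\tau(c),\theta(|v|)\},\qquad b=\max\{\tau(c),-\theta(|v|)\}.
\end{gather*}
The two definitions agree at $|v|=R$, and the family is continuous by Lemma \ref{continuity}. It equals $\Pi^e_{\tau(c)}$ at $|v|=R+1$, it equals $\R^{n+1}$ at $c=\infty$, and it is empty at $c=-\infty$. This proves (i).

The union with $\Pi^e_a$ is nontrivial only if $c>-R/2$, and the intersection with $\Pi^e_b$ is nontrivial only if $c<R/2$. Since $a\leq b$, the set removed by the intersection is contained in $E_{(Re,c)}$. So Lemmas \ref{cutting} and \ref{large} and Proposition \ref{area}(b) give, for $|v|\geq R$,
\[
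P(G_{(v,c)})\leq F(V)-\sigma(1)+\tfrac14\sigma(1)+\tfrac14\sigma(1)<F(V).
\]
With Proposition \ref{area}(a),(b), this proves (ii). Part (iii) follows from Proposition \ref{area}(c), because we have added at most two hyperplanes to the boundary.
\end{proof}

\section{Proof of the entropy gap theorem}\label{sec-gap}

\subsection{Min-max theory}
Let $N$ be a closed connected Riemannian manifold of dimension $n+1\geq3$. Consider the space of boundaries $\partial\Omega$, modulo $2$, of sets $\Omega\subset N$ of finite perimeter, with the flat topology. It is doubly covered by the space of the sets $\Omega$, and the deck transformation is the passage to the complement.

Following \cite{MN3}, a continuous family of boundaries over a finite complex is a \emph{$k$-sweepout} if the class $\lambda\in H^1(\,\cdot\,;\mathbb Z_2)$ of the induced double cover satisfies $\lambda^k\neq0$. We also require that there is no concentration of mass, that is, the area in balls of radius $r$ tends to zero uniformly as $r\to0$. The width $\omega_k(N)$ is the infimum over all $k$-sweepouts of the supremum of the area.

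\begin{theorem}[min-max theorem with index bound]\label{minmax}
For every $k\geq1$ there is a stationary integral $n$-varifold in $N$ of mass $\omega_k(N)$ whose support is a smooth embedded minimal hypersurface outside a closed set of dimension at most $n-7$. The regular part of the support has Morse index at most $k$.
\end{theorem}

This is due to Marques-Neves \cite{MN2} for $n\leq6$ and to Y.~Li \cite{Li} for all $n$. It also follows from the Allen-Cahn theory of \cite{GG,Gas} together with \cite{Dey}.

\subsection{Closed approximations of Gaussian space}
In polar coordinates, $g=\rho^{2/n}g_{\mathrm{Euc}}$ has the form $ds^2+h(s)^2g_{S^n}$ for $0\leq s<s_\infty$, where
\[
ds=\rho^{1/n}d|x|,\qquad h=\rho^{1/n}|x|,\qquad h'(s)=1-\frac{|x|^2}{2n}.
\]
In particular, $h'\leq-1$ for $|x|\geq2\sqrt n$. Let $s(L)$ be the value of $s$ at $|x|=L$. For each integer $j>2\sqrt n$, choose $b_j\in(s(j),s_\infty)$ and a smooth function $h_j\leq h$ on $[0,b_j]$ such that
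\[
h_j=h\ \text{ on }[0,s(j)],\qquad h_j'\leq-1\ \text{ on }[s(j),b_j],\qquad h_j=b_j-s\ \text{ near }b_j .
\]
To obtain $h_j$, let it drop steeply just after $s(j)$ until it is very small, and then continue with slope $-1$.

The metric $ds^2+h_j^2g_{S^n}$ is smooth on a sphere, which consists of a Euclidean ball containing $B_j$ and a pole at $s=b_j$. On this ball the metric is at most $g$, and on $B_j$ it equals $g$.

\subsection{Conclusion of the argument}
\begin{proof}[Proof of Theorem \ref{main}]
By induction we may assume \eqref{IH}. We first show that there is no nonflat shrinker $V\neq\mathbb S$ with $F(V)\leq\Lambda_n$.

Suppose that $V$ is one. Its support is not contained in $\mathbb S$, since otherwise $V$ would be a multiple of $\mathbb S$ by the constancy theorem. Choose $\psi\in C_c^\infty(\R^{n+1}\setminus\mathbb S)$ with $0\leq\psi\leq1$ and $\int\psi\rho\,d\|V\|>0$. For large $j$, let $N_j$ be the sphere constructed above with the metric
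\[
(1-\psi/j)^{2/n}\big(ds^2+h_j^2g_{S^n}\big).
\]
These metrics converge to $g$ smoothly on compact subsets of $\R^{n+1}$. Near $\mathbb S$ they equal $g$. Write $\omega^j=\omega_{n+2}(N_j)$.

\begin{claim}[upper bound]\label{upper}
We have $\omega^j<\Lambda_n$.
\end{claim}
\begin{proof}[Proof of claim]
By Proposition \ref{regularity}, Theorem \ref{sweepout} applies to $V$. We restrict the sets $G_z$ to the Euclidean ball $N_j\setminus\{\text{pole}\}$. By (i), their boundaries define a continuous family over $\R P^{n+2}$, which is $D$ with antipodal boundary points identified. Along a diameter of $D$ the set changes into its complement. So the induced double cover is nontrivial, and $\lambda^{n+2}\neq0$.

Away from the pole there is no concentration of mass by (iii). The area of $\partial G_z$ in $\{s>b_j-r\}$ is at most $\Lambda_n\sup_{s>b_j-r}(h_j/h)^{n-1}$, which tends to zero with $r$. Thus the family is an $(n+2)$-sweepout of $N_j$.

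The area of $\partial G_z$ in $N_j$ is at most
\[
P(G_z)-\frac1j\int\psi\rho\,d|D1_{G_z}| .
\]
By lower semicontinuity, the last integral has a positive lower bound for $z$ in a neighborhood $O$ of $0$. Applying (ii) inside and outside $O$ gives $\omega^j<F(V)\leq\Lambda_n$.
\end{proof}

\begin{claim}[lower bound]\label{lower}
We have $\liminf_{j\to\infty}\omega^j>1$.
\end{claim}
\begin{proof}[Proof of claim]
Take an $(n+2)$-sweepout of $N_j$ whose areas are at most $\omega^j+1/j$. The map
\[
\Omega\mapsto\int_{B_j}(2\cdot1_\Omega-1)\,(1,x)\,\rho\,dx\in\R^{n+2}
\]
is odd on the induced double cover. Since $\lambda^{n+2}\neq0$, it vanishes at some $\Omega_j$ by the Borsuk-Ulam theorem.

Suppose that the claim fails. Then a subsequence of the $\Omega_j$ converges in $L^1_{\mathrm{loc}}(\R^{n+1})$ to a set $\Omega$ with $P(\Omega)\leq1$, with Gaussian measure $1/2$, and with $\int_\Omega x\rho=0$. By the Gaussian isoperimetric inequality and its equality case \cite{CK}, every set of Gaussian measure $1/2$ has $P\geq1$, with equality only for half-spaces. But a half-space has $\int_\Omega x\rho\neq0$.
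\end{proof}

Let $V_j$ be the varifold in $N_j$ given by Theorem \ref{minmax} with $k=n+2$.

\begin{claim}[no loss of mass]\label{tight}
We have $\lim_{L\to\infty}\limsup_{j\to\infty}\|V_j\|(N_j\setminus B_L)=0$.
\end{claim}
\begin{proof}[Proof of claim]
Fix $L_0\geq2\sqrt n$ with $\spt\psi\subset B_{L_0}$. Let $\chi(s)$ be a cutoff function that vanishes for $s\leq s(L_0)$ and equals $1$ for $s\geq s(L_0+1)$. For $\eps>0$, the vector field
\[
X=\chi\,(h_j+\eps)^{-1/2}\,h_j\partial_s
\]
is $C^1$ on $N_j$. Outside $B_{L_0}$ the covariant derivative of $h_j\partial_s$ is $h_j'$ times the identity. So on $\{\chi=1\}$, for every $n$-plane $T$,
\[
\Div_TX=\frac{h_j'}{(h_j+\eps)^{1/2}}\Big(n-\frac{h_j\,|\nabla^Ts|^2}{2(h_j+\eps)}\Big)\leq-(h_j+\eps)^{-1/2}.
\]
Elsewhere $|\Div_TX|\leq C$, with $C$ independent of $j$ and $\eps$. For $L_0+1\leq L\leq j$ we have $h_j\leq h(s(L))$ outside $B_L$. Stationarity and Claim \ref{upper} then give, as $\eps\to0$,
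\[
\|V_j\|(N_j\setminus B_L)\leq C\Lambda_n\,h(s(L))^{1/2}.
\]
The right hand side tends to zero as $L\to\infty$.
\end{proof}

By Allard's compactness theorem \cite{All}, a subsequence of the $V_j$ converges on $\R^{n+1}$ to an integral varifold $V_\infty$ that satisfies \eqref{stationary}. By the three claims,
\[
1<F(V_\infty)=\lim_{j\to\infty}\omega^j\leq\Lambda_n .
\]
So $V_\infty$ is a nonflat shrinker, and it has multiplicity one on its regular part. By Allard's regularity theorem, the convergence is smooth with multiplicity one on compact subsets of the regular part. A finite-dimensional space of compactly supported variations on which $I$ is negative definite therefore gives such a space on $\spt V_j$ for large $j$. Hence $V_\infty$ has index at most $n+2$. By Proposition \ref{index}, $V_\infty=\mathbb S$.

It follows that for large $j$ the support of $V_j$ contains a closed hypersurface that is smoothly close to $\mathbb S$. Since the metric of $N_j$ equals $g$ near $\mathbb S$, this hypersurface is a closed shrinker with $H>0$. By Huisken's theorem \cite{Hui} it is $\mathbb S$. Thus $\omega^j\geq\Lambda_n$, which contradicts Claim \ref{upper}.

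It remains to find $\delta_n$. If there is no such constant, then there are nonflat shrinkers $V_i\neq\mathbb S$ with $F(V_i)\to\Lambda_n$. By Lemma \ref{basic}(i), a subsequence converges without loss of mass to a shrinker with $F=\Lambda_n$. By what we have proved, the limit is $\mathbb S$. As in the previous paragraph, $V_i=\mathbb S+V_i'$ for large $i$, where $V_i'$ is a shrinker or zero. Since $F(V_i')\to0$, Lemma \ref{basic}(ii) gives $V_i'=0$. This contradiction completes the proof.
\end{proof}

\section{Applications}\label{sec-app}
Every tangent flow of an integral Brakke flow of finite entropy, at a point of its support or at $-\infty$, agrees for $t<0$ with $\sqrt{-t}\,V$ for some shrinker $V$; see \cite{Hui,Whi1}. The number $F(V)$ is the corresponding limit of the density ratios, and it is at most the entropy of the flow.

\begin{proof}[Proof of Corollary \ref{cor-reg}]
At a point of density less than $\Lambda_n+\delta_n$, Theorem \ref{main} shows that every tangent flow is flat or the round shrinking sphere. In the first case the density is $1$, so the point is regular. In the second case the density is $\Lambda_n$. This proves (a).

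Suppose that (b) fails. The point selection argument of \cite{Whi2} then produces a smooth ancient flow with bounded curvature, with $|A|=1$ at the space-time origin, and with all density ratios at most $\Lambda$. By Theorem \ref{main}, its tangent flow at $-\infty$ is flat. By monotonicity, all density ratios at the origin equal $1$. So the flow is a static hyperplane, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cyl}]
If $V=\R^k\times V'$, then $V'$ is a shrinker in $\R^{n-k+1}$ with $F(V')=F(V)$. So (a) is Theorem \ref{main} in dimension $n-k$. Under the hypothesis of (b), every tangent flow that splits off $\R^k$ is flat, and so it occurs only at regular points. The conclusion follows from White's stratification theorem \cite{Whi1}, by which the points of a time slice at which no tangent flow splits off $\R^k$ form a set of dimension at most $k-1$.
\end{proof}

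\begin{proof}[Proof of Corollary \ref{cor-cone}]
A nonflat stationary integral cone is a nonflat shrinker different from $\mathbb S$, and its density equals its Gaussian area. So the first statement follows from Theorem \ref{main} and \eqref{stone}. The second follows by applying it to tangent cones and using Allard's regularity theorem.
\end{proof}

\end{document}
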